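\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\numberwithin{equation}{section}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Span}{\operatorname{Span}}
\newcommand{\Res}{\operatorname*{Res}}

\title{A defect relation for values of entire holonomic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a number field, and let $f_1,\ldots,f_m$ be entire functions of order at most $\rho$, linearly independent over $K(z)$, which solve a linear differential system over $K(z)$. Writing $r(x)$ for the dimension of the $K$-vector space spanned by $f_1(x),\ldots,f_m(x)$, we show that the sum of $m/r(x)-1$ over all non-singular points $x\in K$ is at most $(m-1)\rho[K:\Q]$. Equality can occur. Hence the linear independence given by the Siegel-Shidlovsky theorem holds, with no arithmetic assumption on Taylor coefficients, at all but at most $(m-1)^2\rho[K:\Q]$ of these points. A similar statement follows for polynomial relations of bounded degree.

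The argument combines an interpolation determinant, a form of Shidlovsky's lemma for semistable data, and an induction on $m$.
\end{abstract}

\section{Introduction}

Throughout, $K\subset\C$ is a number field. We put $\kappa=[K:\Q]$ if $K\subset\R$, and $\kappa=\frac12[K:\Q]$ otherwise. Consider a differential system
\begin{equation}\label{eqsys}
Y'=AY,\qquad A\in{\rm Mat}_m(K(z)).
\end{equation}
By an \emph{ordinary point} we mean an element of $K$ which is not a pole of $A$. Given a non-zero entire solution $f={}^t(f_1,\ldots,f_m)$ and an ordinary point $x$, let
$$r(x)=\dim_K\Span_K\big(f_1(x),\ldots,f_m(x)\big)\in\{1,\ldots,m\}.$$
If the functions $f_j$ are linearly independent, one expects their values to be so as well, apart from accidents. For $E$-functions this is known in a definitive form, after the work of Siegel \cite{Siegel}, Shidlovsky \cite{Shid}, Nesterenko-Shidlovsky \cite{NS}, Andr\'e \cite{Andre} and Beukers \cite{Beukers} (see also \cite{AF}).

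\begin{Th}[Siegel-Shidlovsky, Beukers]\label{thSS}
If $f_1,\ldots,f_m$ are $E$-functions, linearly independent over $\overline\Q(z)$, then $r(x)=m$ at every non-zero ordinary point.
\end{Th}

Every entire solution of \eqref{eqsys} has finite order, but few of them consist of $E$-functions. The order may exceed $1$, the Taylor coefficients may have large denominators or be transcendental, and Galois conjugates of $f$ need not be entire. In this generality the classical tool is the Schneider-Lang theorem (\cite{Lang}, \cite[Chapitre 3]{Wald}), which gives the following when applied to $z$ and to quotients of the $f_j$.

\begin{Th}[Schneider-Lang]\label{thSL}
If $f$ has order at most $\rho$ and some quotient $f_i/f_j$ is a transcendental function, then $r(x)=1$ for at most $\rho[K:\Q]$ ordinary points.
\end{Th}

This concerns points where as many as $m-1$ independent relations hold. For $m\geq3$ it leaves open the possibility that at every rational point there is one relation, with coefficients depending on the point. We rule this out, and show that all exceptional points, whatever their rank, obey a single inequality reminiscent of the defect relations of value distribution theory.

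\begin{Th}\label{thmain}
Let $f$ be an entire solution of \eqref{eqsys} of order at most $\rho$, with $f_1,\ldots,f_m$ linearly independent over $K(z)$. Then
\begin{equation}\label{eqdefect}
\sum_{x}\Big(\frac m{r(x)}-1\Big)\leq(m-1)\kappa\rho,
\end{equation}
where $x$ runs through all ordinary points. In particular, there are at most $(m-1)^2\kappa\rho$ ordinary points $x$ for which $f_1(x),\ldots,f_m(x)$ are linearly dependent over $K$.
\end{Th}

Keeping only the terms with $r(x)=1$ gives back the bound of Theorem \ref{thSL}. The matrix $A$ enters only through its size and through $\rho$, and the heights of the points and of the relations play no part. Here are three examples with $K=\Q$.
\begin{itemize}
\item Let $f_j=e^{(j-1)Q(z)}$, where $Q\in\Q[z]$ has degree $\rho\geq1$ and $\rho$ distinct rational roots. Then $r(x)=1$ at these roots, so that \eqref{eqdefect} is an equality.
\item Let $f_j=\exp(2^jz-4^j)$, so that $\rho=1$. We have $f_i(x)=f_j(x)$ at $x=2^i+2^j$. This gives $m(m-1)/2$ exceptional points, against the bound $(m-1)^2$.
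\item Let $f$ consist of the $m=2n$ functions $\cosh\sqrt{u_j}$ and $\sinh\sqrt{u_j}/\sqrt{u_j}$, where $u_j=1+j(z-1)$ and $1\leq j\leq n$. Then $\rho=1/2$ and $r(1)=2$. The point $1$ contributes $n-1$ to a sum which is bounded by $n-\frac12$.
\end{itemize}

For one function taken alone, Theorem \ref{thmain} gives a finiteness statement, where general counting methods such as \cite{BP} give bounds that grow with the height.

\begin{Cor}\label{corone}
Let $y$ be an entire function, not a polynomial, which solves a linear differential equation over $K(z)$. Then there are only finitely many $x\in K$ with $y(x)\in K$. More precisely, let $\rho$ be the order of $y$, and let $n$ be least such that
$$y^{(n)}=b+a_0y+\cdots+a_{n-1}y^{(n-1)}\qquad\text{with }b,a_0,\ldots,a_{n-1}\in K(z).$$
Apart from poles of these coefficients, the number of such $x$ is at most $n^2\kappa\rho$.
\end{Cor}

The next statement is a sample of what can be said about a specific equation. The initial conditions are arbitrary complex numbers.

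\begin{Cor}\label{corschr}
Let $V\in\Q[z]$ have odd degree $d$, and let $y\neq0$ satisfy $y''=Vy$. Then $1$, $y(x)$, $y'(x)$ are linearly independent over $\Q$ for every rational number $x$, with at most $2d+4$ exceptions.
\end{Cor}

\bigskip

We turn to polynomial relations. Say that \emph{relations of degree $d$ lift at $x$} if every $R\in K[X_1,\ldots,X_m]$ of degree at most $d$ with $R(f(x))=0$ can be written $R=\widetilde R(x,X)$, where $\widetilde R\in K[z,X_1,\ldots,X_m]$ has degree at most $d$ in $X$ and $\widetilde R(z,f(z))$ vanishes identically.

\begin{Th}\label{thpol}
Let $f$ be an entire solution of \eqref{eqsys} of order at most $\rho$.
\begin{itemize}
\item[$(i)$] For every $d\geq1$, relations of degree $d$ lift at all ordinary points, with at most $\kappa\rho\big(\binom{m+d}{m}-1\big)^2$ exceptions.
\item[$(ii)$] Suppose that $f(x)\in K^m$ for all $x$ in a set $S_0$ of at least $\kappa\rho$ ordinary points. Then relations of all degrees lift at every ordinary point $x\notin S_0$, and the transcendence degree of $K(f(x))$ over $K$ equals that of $K(z,f)$ over $K(z)$.
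\end{itemize}
\end{Th}

Part $(ii)$ is close to a theorem of Gasbarri \cite{Gasbarri}, and for $\kappa=\rho=1$ it falls within the theory of $E$-functions. We state it because it shows that these algebraic independence results correspond to equality in \eqref{eqdefect}.

Finally, several essential singularities may be allowed, and it is enough that the line spanned by the solution be single-valued. This covers Floquet solutions of systems with trigonometric coefficients.

\begin{Th}\label{thfloquet}
Let $a,b\geq0$ be integers. Assume that the entries of $zA$ are $K$-linear combinations of $z^{-a},\ldots,z^b$, and that \eqref{eqsys} is irreducible over $K(z)$. Let $y\neq0$ be a solution which is an eigenvector of the monodromy around $0$. Then the components of $y(x)$ are linearly independent over $K$ for all $x\in K^*$, with at most $(m-1)^2\kappa(a+b)$ exceptions.
\end{Th}

The limits of these results should be stated. We bound the number of exceptional points but do not locate them. Moreover the bound in Theorem \ref{thpol}$(i)$ grows with $d$, so that it does not yield transcendence.

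\bigskip

Our proof uses an interpolation determinant in the sense of Laurent \cite{Laurent}. The closest earlier argument is Bertrand's proof \cite{Bertrand} of the Siegel-Shidlovsky theorem. There, vanishing conditions are imposed at the origin and at one other point, along the smallest space of solutions which is defined over $K$ and contains $f$. We take over this device. The underlying multiplicity estimates go back to Shidlovsky \cite{Shid} and Bertrand-Beukers \cite{BB}; see \cite{Fischler} for several solutions at several points. For versions of Theorem \ref{thSL} with several singularities, see \cite{Herblot}. Three further ingredients lead to \eqref{eqdefect}.
\begin{itemize}
\item No point plays the role of the origin. All exceptional points are used together, with multiplicities proportional to $1/r(x)$. The analytic gain is then quadratic in the left hand side of \eqref{eqdefect}, while the loss due to denominators is linear.
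\item Only $m$ columns of the determinant correspond to each degree. Using this fact in both the arithmetic and the analytic estimate gives the exact constant.
\item The determinant can be chosen non-zero when a semistability condition holds. Otherwise we pass to a destabilizing subsystem, in the spirit of Faltings-W\"ustholz \cite{FW}. With our multiplicities, \eqref{eqdefect} for the subsystem implies \eqref{eqdefect} for the whole system.
\end{itemize}

Section \ref{secinterp} contains the interpolation lemma. In \S\ref{secmain} we state and prove a more general form of Theorem \ref{thmain}, which bounds the rank of a family of vectors. The statements above are derived from it in \S\ref{seccsq}.

\section{The interpolation lemma}\label{secinterp}

Solutions of \eqref{eqsys} are column vectors, whereas elements of $K(z)^m$ are rows. The degree of $P\in K[z]^m$ is the largest degree of its entries. We put $\nabla P=P'+PA$, so that $(Py)'=(\nabla P)y$ for any solution $y$. A $K(z)$-subspace $V$ of $K(z)^m$ is \emph{stable} if $\nabla V\subset V$. The system is irreducible if $0$ and $K(z)^m$ are the only stable subspaces.

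Let $V$ be stable, of dimension $m_1\geq1$. The module $V\cap K[z]^m$ is a direct summand of $K[z]^m$, because the quotient is torsion-free. Let $B$ be an $m_1\times m$ matrix whose rows form a basis of this module. It has a polynomial right inverse $C$, and stability gives
\begin{equation}\label{eqsub}
B'+BA=A_1B\qquad\text{with }A_1=(B'+BA)C.
\end{equation}
Thus $y\mapsto By$ sends solutions of \eqref{eqsys} to solutions of $Y'=A_1Y$, and ordinary points of $A$ are ordinary for $A_1$.

\bigskip

Now let $S$ be a non-empty finite set of ordinary points. For each $x\in S$, let $T_x$ be a positive integer and $W_x\subset K^m$ a space of column vectors, with a fixed basis. Put
$$N=\sum_{x\in S}T_x\dim W_x.$$
For $w\in\C^m$, let $y_{x,w}$ be the solution of \eqref{eqsys} near $x$ with $y_{x,w}(x)=w$. If $w\in K^m$, its Taylor coefficients lie in $K$. We define a $K$-linear map
$$\Phi:K[z]^m\longrightarrow K^N$$
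by sending $P$ to the Taylor coefficients of $Py_{x,w}$ at $x$ of orders $0,\ldots,T_x-1$, for all $x\in S$ and all $w$ in the basis of $W_x$.

The map $\Phi$ is onto. Indeed, completing the basis of $W_x$ to a basis of $K^m$ gives a matrix of solutions which is invertible over $K[[z-x]]$, and the Chinese remainder theorem lets us treat the points of $S$ independently. Therefore $\cE=\ker\Phi$ is a $K[z]$-submodule of $K[z]^m$ of codimension $N$ over $K$.

We call the data $(W_x,T_x)_{x\in S}$ \emph{semistable} if, for every non-zero stable subspace $V$, with $m_1$ and $B$ as above,
\begin{equation}\label{eqss}
\frac1{m_1}\sum_{x\in S}T_x\dim\big(B(x)W_x\big)\geq\frac Nm.
\end{equation}

\begin{Lemma}\label{leminterp}
There is an integer $c\geq0$, depending only on $A$ and $S$, with the following property. If the data are semistable and $D\geq N/m+c$, then the restriction of $\Phi$ to vectors of degree less than $D$ is onto.
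\end{Lemma}

\begin{proof}
Choose a basis $P_1,\ldots,P_m$ of $\cE$ for which the sum of the degrees $d_1\leq\cdots\leq d_m$ is minimal. The leading coefficients of the $P_i$ form a basis of $K^m$, since a linear relation between them would allow us to lower one of the degrees. Consequently
\begin{equation}\label{eqreduced}
\deg\sum_ia_iP_i=\max_i(\deg a_i+d_i)\quad\text{for }a_i\in K[z],
\end{equation}
and $d_1+\cdots+d_m=\deg\det(P_1,\ldots,P_m)=N$. Removing leading terms one at a time, we also see that every element of $K[z]^m$ is congruent modulo $\cE$ to a vector of degree less than $d_m$. So it suffices to prove that $d_m\leq N/m+c$.

Let $g\in K[z]$ be a non-zero polynomial which vanishes on $S$ and is such that $gA$ has polynomial entries. The operator $g\nabla$ increases degrees by at most an integer $c_0\geq0$ depending only on $A$ and $g$. It maps $\cE$ to itself, because $(g\nabla P)y=g\cdot(Py)'$ for any solution $y$.

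Suppose that $d_{j+1}>d_j+c_0$ for some $j<m$. By \eqref{eqreduced}, the vectors $g\nabla P_1,\ldots,g\nabla P_j$ are combinations of $P_1,\ldots,P_j$. The space $V$ spanned by $P_1,\ldots,P_j$ is therefore stable; let $B$ and $A_1$ be attached to it. The matrix with rows $P_1,\ldots,P_j$ equals $RB$, where $R$ is a $j\times j$ polynomial matrix with $\det R\neq0$. The rows of $R$ belong to the kernel of the map $\Phi$ built from $A_1$ and the data $(B(x)W_x,T_x)$. Comparing codimensions and using \eqref{eqss}, we get
$$\deg\det R\geq\sum_{x\in S}T_x\dim\big(B(x)W_x\big)\geq\frac{jN}m.$$
On the other hand $\det R$ divides every $j\times j$ minor of $RB$, so that $\deg\det R\leq d_1+\cdots+d_j$. The mean of $d_1,\ldots,d_j$ is thus at least the mean of $d_1,\ldots,d_m$, which contradicts $d_{j+1}>d_j$.

Hence $d_{j+1}\leq d_j+c_0$ for all $j<m$, and $d_m\leq d_1+mc_0\leq N/m+mc_0$.
\end{proof}

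\section{The general defect relation}\label{secmain}

We state the result in \S\ref{subsecstat} and construct a determinant in \S\ref{subsecdet}. It is bounded from below in \S\ref{subsecarith} and from above in \S\ref{subsecana}. The two bounds are compared in \S\ref{subsecend}, where the unstable case is also treated.

\subsection{Statement}\label{subsecstat}

Let $\Sigma$ be a finite subset of $\C\cup\{\infty\}$ containing $\infty$, and let $U=\C\setminus\Sigma$. If $F$ is a matrix of holomorphic functions on $U$, its \emph{order at} $s\in\Sigma$ is the infimum of the numbers $\beta>0$ such that $\log\|F(z)\|\leq|z-s|^{-\beta}$ near $s$. For $s=\infty$, the right hand side is to be read as $|z|^\beta$. The \emph{total order} of $F$ is the sum of its orders at the points of $\Sigma$.

\begin{Th}\label{thgen}
Let $F$ be an $m\times k$ matrix of holomorphic functions on $U$, with $k\geq1$, of total order at most $\rho$. Assume that:
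\begin{itemize}
\item[$(a)$] $F'=AF+\lambda F$ for some holomorphic function $\lambda:U\to\C$;
\item[$(b)$] for every non-zero $v\in\C^k$, the $m$ components of $Fv$ are linearly independent over $K(z)$.
\end{itemize}
For an ordinary point $x\in U$, let $r(x)$ be the dimension of the $K$-vector space spanned in $\C^k$ by the $m$ rows of $F(x)$. Then $k\leq r(x)\leq m$, and
$$\sum_x\Big(\frac m{r(x)}-1\Big)\leq\Big(\frac mk-1\Big)\kappa\rho,$$
where $x$ runs through the ordinary points in $U$.
\end{Th}

\subsection{Construction of a determinant}\label{subsecdet}

Let $x\in U$ be ordinary. The columns of $F$ are linearly independent solutions of a linear system which is holomorphic at $x$, so $F(x)$ has rank $k$ over $\C$. Let $W_x\subset K^m$ be the common kernel of all rows $a\in K^m$ such that $aF(x)=0$. Then $\dim W_x=r(x)$, and $W_x\otimes_K\C$ contains the columns of $F(x)$. In particular $k\leq r(x)\leq m$. We fix a basis of $W_x$ with entries in the ring of integers $\OK$.

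All terms of the sum in Theorem \ref{thgen} are non-negative. It is therefore enough to consider a non-empty finite set $S\subset U$ of ordinary points with $r(x)<m$, and to bound
$$\sigma=\sum_{x\in S}\Big(\frac m{r(x)}-1\Big)>0.$$
The existence of $S$ implies $k<m$. Let $T$ be a large multiple of $m!$, and put
$$T_x=\frac T{r(x)},\qquad N=|S|\,T,\qquad Z=\sum_{x\in S}T_x,\qquad D=\frac Nm+c,$$
with $c$ given by Lemma \ref{leminterp}. Then
\begin{equation}\label{eqZ}
mZ-N=\sigma T\qquad\text{and}\qquad kZ\leq N.
\end{equation}
Whether the data $(W_x,T_x)$ are semistable does not depend on $T$. \emph{Until the end of \S\ref{subsecana} we assume that they are.} Constants implied by $O(\cdot)$ may depend on everything except $T$.

Let $e_1,\ldots,e_m$ be the canonical basis of row vectors. By Lemma \ref{leminterp}, the $N\times mD$ matrix of $\Phi$ on the vectors $z^\ell e_j$ ($0\leq\ell<D$, $1\leq j\leq m$) has rank $N$. We complete it to an invertible matrix by adding $mc$ rows, each with one entry equal to $1$ and the others equal to $0$. Let $\Delta\in K^*$ be the resulting determinant. Exactly $T$ of its rows are attached to each $x\in S$.

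\subsection{The arithmetic lower bound}\label{subsecarith}

\begin{Lemma}\label{lemarith}
We have $\displaystyle\log|\Delta|\geq-\frac{\kappa\sigma}{2m}\,T^2\log T-O(T^2)$.
\end{Lemma}

\begin{proof}
Write $A=M_1/g$, where $g\in\OK[z]$ has no zero in $S$ and $M_1$ has entries in $\OK[z]$. Every solution of \eqref{eqsys} satisfies $g^ny^{(n)}=M_ny$, where
$$M_{n+1}=gM_n'-ng'M_n+M_nM_1.$$
The entries of $M_n$ lie in $\OK[z]$ and have degree $O(n)$. Hence there is an integer $q\geq1$ such that $qx\in\OK$ and $q^ny_{x,w}^{(n)}(x)\in\OK^m$ for all $x\in S$, all $w$ in the basis of $W_x$ and all $n\geq0$.

Fix $x\in S$ and write $r=r(x)$. The block of rows attached to $x$ is a product $Y_xH_x$. Here $H_x$ expresses the vectors $z^\ell e_j$ in terms of the vectors $(z-x)^\ell e_j$, so that $q^DH_x$ has entries in $\OK$. The entry of $Y_x$ in row $(t,w)$ and column $(\ell,j)$ is
$$\frac{e_j\,y_{x,w}^{(t-\ell)}(x)}{(t-\ell)!}\quad\text{if }t\geq\ell,\qquad 0\quad\text{otherwise.}$$
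Consider a non-zero term in the expansion of a $T\times T$ minor of $Y_x$. It matches the $T$ rows with $T$ distinct columns. Each $t\in\{0,\ldots,T/r-1\}$ occurs $r$ times, and each value of $\ell$ occurs at most $m$ times. Therefore
$$\sum(t-\ell)\leq r\binom{T/r}2-m\binom{T/m}2=\frac{T^2}2\Big(\frac1r-\frac1m\Big).$$
The sum of the right hand sides over $x\in S$ is $E=\sigma T^2/(2m)$.

Expand $\Delta$ by Laplace's rule along the blocks of rows, and apply the Cauchy-Binet formula to each product $Y_xH_x$. The $p$-adic valuation of $n!$ is at most $n/(p-1)$, and only factorials of integers less than $T$ occur. It follows that $\mathcal D\Delta\in\OK$, where
$$\mathcal D=q^{ND+\lfloor E\rfloor}\prod_{p\leq T}p^{\lfloor E/(p-1)\rfloor}.$$
By Mertens' estimate, $\log\mathcal D\leq E\log T+O(T^2)$.

Let $\tau:K\to\C$ be an embedding. Applying $\tau$ to the Taylor series of $y_{x,w}$ gives a solution of the conjugate system at its non-singular point $\tau(x)$, hence a convergent series. So all entries of the conjugate matrix are bounded by $e^{O(T)}$, and $|\tau(\Delta)|\leq e^{O(T^2)}$.

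The norm of $\mathcal D\Delta$ is a non-zero rational integer. The inclusion of $K$ in $\C$ and its complex conjugate account for $[K:\Q]/\kappa$ embeddings, so that
$$1\leq\mathcal D^{[K:\Q]}\,|\Delta|^{[K:\Q]/\kappa}\,e^{O(T^2)}.$$
This proves the lemma.
\end{proof}

\subsection{The analytic upper bound}\label{subsecana}

For each $s\in\Sigma$, fix a rational number $\beta_s$ greater than the order of $F$ at $s$, and let $\beta=\sum_s\beta_s$.

\begin{Lemma}\label{lemana}
We have $\displaystyle\log|\Delta|\leq-\frac{k\sigma^2}{2m(m-k)\beta}\,T^2\log T+O(T^2)$.
\end{Lemma}

\begin{proof}
Choose a periodic sequence $(s_i)_{i\geq1}$ in $\Sigma$ in which each $s$ has frequency $\beta_s/\beta$. For $\ell\geq0$ put
$$Q_\ell(z)=\prod_{1\leq i\leq\ell,\ s_i\neq\infty}(z-s_i);$$
if $\Sigma=\{\infty\}$ then $Q_\ell=1$. Let $\xi_0,\ldots,\xi_{Z-1}$ be a list in which each $x\in S$ appears $T_x$ times. We first change the columns and the rows of $\Delta$.

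\medskip

\emph{Columns.} We replace the vectors $z^\ell e_j$ by
$$P_{\ell,j}=(z-\xi_0)^\ell\,\frac{Q_{D-1}}{Q_\ell}\,e_j\qquad(0\leq\ell<D,\ 1\leq j\leq m).$$
These are polynomial vectors of degree less than $D$, with coefficients bounded by $e^{O(T)}$. Their matrix in the basis $(z-\xi_0)^\ell e_j$ is triangular, and its diagonal entries $(Q_{D-1}/Q_\ell)(\xi_0)$ have modulus between $e^{-O(T)}$ and $e^{O(T)}$. This operation changes $\log|\Delta|$ by $O(T^2)$.

\medskip

\emph{Rows.} For each $x\in S$, we replace the basis of $W_x$ by a basis of $W_x\otimes\C$ which contains the $k$ columns of $F(x)$. This changes $\log|\Delta|$ by $O(T)$. At this stage all entries are bounded by $e^{O(T)}$.

Let $f$ be one of the columns of $F$. There are now $Z$ rows attached to $f$. By $(a)$, near $x\in S$ we have $f=h_x\,y_{x,f(x)}$ with $h_x(z)=\exp\int_x^z\lambda$. Put
$$G_P=\frac{Pf}{Q_{D-1}}.$$
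The Taylor coefficients of $G_P$ at $x$ are obtained from those of $Py_{x,f(x)}$ by a triangular transformation with diagonal entries $1/Q_{D-1}(x)$. At the cost of $O(T^2)$ in $\log|\Delta|$, we may thus take as rows the linear forms $J_0,\ldots,J_{Z-1}$, where $J_t(P)$ is the Taylor coefficient of $G_P$ at $\xi_t$ of order $\#\{i<t:\xi_i=\xi_t\}$. Next, let
$$\Lambda_t(P)=\sum_{x\in S}\Res_{z=x}\frac{G_P(z)Q_t(z)}{(z-\xi_0)\cdots(z-\xi_t)}\qquad(0\leq t<Z).$$
This is a linear combination of $J_0,\ldots,J_t$, in which $J_t$ has coefficient
$$Q_t(\xi_t)\prod_{i<t,\ \xi_i\neq\xi_t}(\xi_t-\xi_i)^{-1}.$$
The modulus of this number lies between $e^{-O(T)}$ and $e^{O(T)}$. So replacing the $J_t$ by the $\Lambda_t$ again changes $\log|\Delta|$ by $O(T^2)$. We do this for each of the $k$ columns $f$, and call the $kZ$ rows thus obtained \emph{special}.

\medskip

\emph{Entries of the special rows.} Writing $a^+=\max(a,0)$, we claim that
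\begin{equation}\label{eqentry}
|\Lambda_t(P_{\ell,j})|\leq e^{O(T)}\,T^{-(t-\ell)^+/\beta}.
\end{equation}
By the residue theorem,
$$\Lambda_t(P_{\ell,j})=\frac1{2\pi i}\int_\Gamma f_j(z)\,\frac{Q_t(z)}{Q_\ell(z)}\,\frac{(z-\xi_0)^\ell}{(z-\xi_0)\cdots(z-\xi_t)}\,dz,$$
where $\Gamma$ is the oriented boundary of a large disc from which small discs around the finite points of $\Sigma$ have been removed. Fixed radii give the bound $e^{O(T)}$, which settles the case $t\leq\ell$.

For $t>\ell$ we use the circles $|z|=T^{1/\beta_\infty}$ and $|z-s|=T^{-1/\beta_s}$. On all of them $|f_j|\leq e^{O(T)}$. Let
$$n_s=\#\{i:\ell<i\leq t,\ s_i=s\}=(t-\ell)\frac{\beta_s}\beta+O(1).$$
On the circle around a finite point $s$, the rational factor of the integrand is bounded by $e^{O(T)}|z-s|^{n_s}$. This rational factor has degree $-n_\infty-1$, and on the large circle it is bounded by $e^{O(T)}|z|^{-n_\infty-1}$. The circle attached to any $s\in\Sigma$ therefore contributes at most $e^{O(T)}T^{-n_s/\beta_s}$, and \eqref{eqentry} follows.

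\medskip

\emph{Expansion of the determinant.} The transformed determinant is a sum of $(mD)!$ terms. In each of them the special rows are matched with distinct columns. By \eqref{eqentry}, such a term is bounded by $e^{O(T^2)}T^{-X/\beta}$, where $X=\sum(t-\ell)^+$, the sum being over the special rows. For any real $u$ we have $(t-\ell)^+\geq(t-u)^+-(\ell-u)^+$. Each $t<Z$ occurs $k$ times and each $\ell<D$ at most $m$ times, so that
\begin{equation}\label{eqX}
X\geq k\sum_{t=0}^{Z-1}(t-u)^+-m\sum_{\ell=0}^{D-1}(\ell-u)^+.
\end{equation}
We take $u=(N-kZ)/(m-k)$. By \eqref{eqZ} we have $u\geq0$, and
$$Z-u=\frac{\sigma T}{m-k},\qquad D-u=\frac{k\sigma T}{m(m-k)}+c.$$
Hence \eqref{eqX} gives
$$X\geq\frac k2(Z-u)^2-\frac m2(D-u)^2-O(T)=\frac{k\sigma^2T^2}{2m(m-k)}-O(T).$$
Since $\log(mD)!=O(T\log T)$, the lemma follows.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thgen}}\label{subsecend}

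We fix $k$ and argue by induction on $m\geq k$. If $m=k$ then $r(x)=m$ for all $x$, and there is nothing to prove. Let $m>k$, and let $S$ and $\sigma$ be as in \S\ref{subsecdet}.

Assume first that the data are semistable. Comparing Lemmas \ref{lemarith} and \ref{lemana} as $T\to\infty$ yields
$$\frac{k\sigma^2}{2m(m-k)\beta}\leq\frac{\kappa\sigma}{2m},$$
that is, $\sigma\leq(m/k-1)\kappa\beta$. Since $\beta$ can be taken arbitrarily close to the total order of $F$, the required bound holds.

Assume now that \eqref{eqss} fails for a stable subspace $V$. Its dimension $m_1$ is less than $m$, because \eqref{eqss} is an equality for $V=K(z)^m$. With $B$ and $A_1$ as in \eqref{eqsub}, the matrix $F_1=BF$ satisfies $F_1'=A_1F_1+\lambda F_1$ and has total order at most $\rho$. It inherits $(b)$ from $F$, since the rows of $B$ are linearly independent over $K(z)$. In particular $m_1\geq k$, and the induction hypothesis applies to $F_1$. Let $r_1(x)$ be the corresponding rank at $x\in S$.

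For a row $a\in K^{m_1}$, we have $aF_1(x)=0$ if and only if $aB(x)$ vanishes on $W_x$. Therefore $r_1(x)=\dim(B(x)W_x)\leq r(x)$, and the failure of \eqref{eqss} reads
$$\frac m{m_1}\sum_{x\in S}\frac{r_1(x)}{r(x)}<|S|.$$
It follows that
$$\sigma=\sum_{x\in S}\frac m{r(x)}-|S|<\frac m{m_1}\sum_{x\in S}\frac{m_1-r_1(x)}{r(x)}\leq\frac m{m_1}\sum_{x\in S}\Big(\frac{m_1}{r_1(x)}-1\Big).$$
By the induction hypothesis, the right hand side is at most
$$\frac m{m_1}\Big(\frac{m_1}k-1\Big)\kappa\rho=\Big(\frac mk-\frac m{m_1}\Big)\kappa\rho\leq\Big(\frac mk-1\Big)\kappa\rho.$$
Theorem \ref{thgen} is proved.\qed

\section{Proof of the consequences}\label{seccsq}

\subsection{Proof of Theorem \ref{thmain} and its corollaries}

Inequality \eqref{eqdefect} is the case $k=1$, $\Sigma=\{\infty\}$, $\lambda=0$ of Theorem \ref{thgen}. A point with $r(x)\leq m-1$ contributes at least $1/(m-1)$ to the sum, which gives the second assertion of Theorem \ref{thmain}.

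For Corollary \ref{corone}, note that $n\geq1$ because $y$ is not a rational function. By minimality of $n$, the $n+1$ functions $1,y,\ldots,y^{(n-1)}$ are linearly independent over $K(z)$. They have order at most $\rho$, and they solve a system whose poles are those of $b,a_0,\ldots,a_{n-1}$. If $y(x)\in K$ then their values at $x$ are linearly dependent over $K$, and Theorem \ref{thmain} applies with $m=n+1$.

For Corollary \ref{corschr}, we use $f={}^t(1,y,y')$. The system has no pole, and it is classical that $y$ has order $1+d/2$ (see \cite[Chapter 5]{Laine}). Theorem \ref{thmain} then gives the bound $4(1+d/2)=2d+4$, provided that $1,y,y'$ are linearly independent over $\Q(z)$. To check this, observe that $u'+u^2=V$ has no solution $u\in\C(z)$: at infinity the left hand side is either bounded or has a pole of even order. Hence $y'/y$ is not rational, and $y$, $y'$ are linearly independent over $\C(z)$. If $ay+by'=1$ with $a,b\in\Q(z)$, differentiation gives $(a'+bV)y+(a+b')y'=0$. Then $a=-b'$, $b\neq0$ and $b''=Vb$, so that $u=b'/b$ is a rational solution of $u'+u^2=V$. This is impossible.

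\subsection{Proof of Theorem \ref{thpol}}

Let $n=\binom{m+d}m$, and let $h$ be the column of all $n$ monomials of degree at most $d$ in $f_1,\ldots,f_m$. It is entire of order at most $\rho$, and $h'=A_dh$ for a matrix $A_d$ over $K(z)$ whose poles are among those of $A$. Let $\mu\geq1$ be the dimension of the $K(z)$-span of the components of $h$. Let $r_d(x)$ be the dimension of the $K$-span of their values at $x$.

The rows $P\in K[z]^n$ with $Ph=0$ form a direct summand of $K[z]^n$, of rank $n-\mu$. Choose $G\in{\rm GL}_n(K[z])$ whose last $n-\mu$ rows are a basis of it. The last $n-\mu$ components of $Gh$ vanish, and the first $\mu$ form a vector $\widetilde h$ with linearly independent components over $K(z)$. This vector solves the system given by the upper left $\mu\times\mu$ block of $(G'+GA_d)G^{-1}$, which has no pole at an ordinary point of $A$. As $G(x)\in{\rm GL}_n(K)$, the components of $\widetilde h(x)$ and of $h(x)$ span the same $K$-vector space. Theorem \ref{thmain} therefore gives
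\begin{equation}\label{eqmon}
\sum_x\Big(\frac\mu{r_d(x)}-1\Big)\leq(\mu-1)\kappa\rho.
\end{equation}

If $r_d(x)=\mu$, the $K$-linear relations between the components of $h(x)$ form a space of dimension $n-\mu$. This space is spanned by the last $n-\mu$ rows of $G(x)$, so relations of degree $d$ lift at $x$. By \eqref{eqmon} there are at most $(\mu-1)^2\kappa\rho\leq(n-1)^2\kappa\rho$ other ordinary points. This proves $(i)$.

Under the assumption of $(ii)$ we have $r_d(x)=1$ for $x\in S_0$, and these points contribute at least $(\mu-1)\kappa\rho$ to \eqref{eqmon}. Hence $r_d(x)=\mu$ for every ordinary point $x\notin S_0$ and every $d$, and all relations lift. Finally, as $d\to\infty$ the numbers $r_d(x)$ and $\mu$ are the Hilbert functions of the algebras $K[f(x)]$ over $K$ and $K(z)[f]$ over $K(z)$. They grow polynomially, with degrees equal to the two transcendence degrees in the statement, which are therefore equal.

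\subsection{Proof of Theorem \ref{thfloquet}}

We can write $y=z^\nu f$ with $\nu\in\C$ and $f$ holomorphic on $\C^*$. Then $f'=Af-(\nu/z)f$, which is assumption $(a)$ of Theorem \ref{thgen} for $\Sigma=\{0,\infty\}$. Gronwall's lemma, applied along rays starting from the unit circle, gives
$$\log\|f(z)\|\leq C\big(|z|^{-a}+|z|^b+\big|\log|z|\big|\big)$$
for some constant $C$. So $f$ has total order at most $a+b$. The rows $P\in K(z)^m$ with $Pf=0$ form a proper stable subspace, which is zero by irreducibility; this is assumption $(b)$. Every $x\in K^*$ is ordinary, and $y(x)$ is a non-zero multiple of $f(x)$. Each exceptional point contributes at least $1/(m-1)$ to the sum in Theorem \ref{thgen}, and the result follows.

\end{document}
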